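\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\title[Waists of hyperbolic manifolds]{On the waist of congruence hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\HH}{\mathbf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
Using the known description of their small eigenvalues, we prove that compact congruence hyperbolic manifolds are higher-dimensional topological expanders in the sense of Gromov. If $n\ge 2k+4$ and the injectivity radius is bounded below, every real analytic map from such an $n$-manifold to $\RR^k$ has a fibre whose volume is at least proportional to that of the manifold. The same holds for maps from non-trialitarian $7$-manifolds to the plane and, in a range of codimensions linear in the dimension, in the complex and quaternionic cases. We also obtain a linear lower bound on the number of simplices met by some fibre, for an arbitrary triangulation.
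\end{abstract}
\maketitle

\section{Introduction}

The purpose of this note is to prove linear waist inequalities, in codimension greater than one, for congruence hyperbolic manifolds. Throughout, $X$ is the hyperbolic space of dimension $n$ over $\RR$, $\CC$ or $\HH$, $d$ is its real dimension, and $M=\Gamma\backslash X$ is a compact quotient by a torsion-free congruence group (see \S~\ref{S1}).

A family of manifolds is a \emph{topological $k$-expander} if every reasonable map from one of its members to $\RR^k$ has a fibre of volume at least a fixed multiple of the total volume. For $k=1$ this follows from a spectral gap on functions. Gromov \cite{Gromov1,Gromov2} asked for natural examples of bounded geometry with $k\ge2$. Arithmetic hyperbolic manifolds are a basic test case: Guth \cite{Guth} asks whether a map from an arithmetic hyperbolic $7$-manifold to the plane must have a complicated fibre.

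Simplicial examples are due to Kaufman, Kazhdan and Lubotzky \cite{KKL} and to Evra and Kaufman \cite{EK}. Bader and Sauer \cite{BS} treat $k=2$ for the finite covers of a manifold whose fundamental group has property (T). Fr\k{a}czyk and Lowe \cite{FL} treat $k=2$ for octonionic hyperbolic manifolds, and $k$ up to a fraction of the rank for split groups. For real hyperbolic manifolds, Avramidi and Delzant \cite{AD} show that the number of cells needed for some fibre tends to infinity with the injectivity radius. These results leave the linear inequality open for all $k\ge2$ in the real and complex cases, and for all $k\ge3$ in the quaternionic case.

Fix $k\ge2$ and assume that
\begin{equation}\label{range}
n\ge 2k+4\ \ (\text{real}),\qquad n\ge 2k+3\ \ (\text{complex}),\qquad n\ge k+1\ \ (\text{quaternionic}).
\end{equation}
In the real case we also allow $(n,k)=(7,2)$, provided $\Gamma$ is not trialitarian.

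\begin{thm}\label{T0}
For every $r_0>0$ there is $c=c(X,r_0)>0$ such that the following holds for every compact congruence quotient $M$ of injectivity radius at least $r_0$.
\begin{enumerate}
\item Every continuous map from $M$ to $\RR^k$, or to a finite simplicial complex of dimension $k-1$, has a fibre whose $1$-neighbourhood has volume at least $c\vol(M)$.
\item Every real analytic map $M\to\RR^k$ has a fibre of $(d-k)$-dimensional Hausdorff measure at least $c\vol(M)$.
\item For every triangulation of $M$, every map $M\to\RR^k$ that is affine on simplices has a fibre meeting at least $c\vol(M)$ simplices of dimension $d$.
\end{enumerate}
\end{thm}
This applies in particular to all the congruence covers of a given $M$. In (3) no geometric condition is imposed on the triangulation.\footnote{We do not claim that the range \eqref{range} is optimal. Our method says nothing about maps from $3$-manifolds to the plane.}

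The usual proofs of such inequalities show that small cycles have small fillings, or that minimal submanifolds are large. Both statements fail here. Real hyperbolic congruence manifolds may contain many homologically non-trivial totally geodesic hypersurfaces \cite{Millson}, of volume $o(\vol M)$. We therefore keep the small homology classes and study the relations among them.

The main input is the theorem of Bergeron and Clozel \cite{BC1,BC2} that the small eigenvalues on functions belong to a finite set $\{\lambda_0,\lambda_1,\dots\}$ independent of $M$. In \S~\ref{S1} we deduce from it that every subset of $M$ lies in a ``closed'' set of comparable volume. In \S~\ref{S2} we use their spectral gap on forms to show that the homology of a closed set injects into that of $M$ in low codimension, and behaves well under intersection. In \S~\ref{S3} we prove that the relations among small classes of codimension $j$ have depth less than $j$: each level of relations uses up one of the eigenvalues $\lambda_1,\dots,\lambda_j$. A \v Cech spectral sequence then gives Theorem~\ref{T0} in \S~\ref{S4}.

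Arithmetic enters only through Theorem~\ref{spec} below, and the Ramanujan conjecture is not used. The results of \cite{BC1,BC2} depend on the classifications of Arthur \cite{Arthur} and Mok \cite{Mok}. The last hypotheses of those works are the subject of the preprints \cite{AGIKMS,HD}. Independently of all this, our proof applies to any family of compact oriented quotients of $X$ that satisfies the conclusions of Theorem~\ref{spec}.

\section{Spectral results: functions}\label{S1}

\subsection{} We normalize the curvature of $X$ to be $-1$ in the real case and to range over $[-4,-1]$ otherwise. Congruence groups are those of \cite{BC1,BC2}. They come from a special orthogonal, unitary or quaternionic unitary group over a totally real field, compact at all real places but one. We take $\Gamma$ in the identity component, so that $M$ is oriented.

Define $h_i$ and $\gamma_j$ by the table
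$$
\begin{array}{c|ccc}
 & \RR & \CC & \HH\\ \hline
h_i & n-1-i & 2n-2i & 4n+2-2i\\
\gamma_j & j(n-j) & 2j(n+1) & 4j(n+2)
\end{array}
$$
except that $h_3=7/2$ in the real case $(n,k)=(7,2)$. Put $h=h_0$ and $\lambda_i=h_i(h-h_i)$. Then $h$ is the volume entropy of $X$, and $h_0>\dots>h_{k+1}>h/2$.

\begin{thm}[Bergeron--Clozel]\label{spec}\leavevmode
\begin{itemize}
\item[(i)] The spectrum of the Laplacian on the functions of $M$ is contained in $\{\lambda_0,\dots,\lambda_k\}\cup[\lambda_{k+1},\infty)$.
\item[(ii)] The non-zero eigenvalues on forms of degree at most $k$ are bounded below by a positive constant depending only on $X$.
\end{itemize}
\end{thm}
See \cite[Th\'eor\`emes 1.2, 1.3]{BC1} and \cite[Th\'eor\`emes 1.1, 2.4, 4.8]{BC2}. In the real case they show that an eigenvalue on functions is of the form $i(n-1-i)$ or exceeds $(h^2-1)/4$. In the other cases it is of the form $2i(h-2i)$ or exceeds $h^2/4-1$. Under our assumptions these thresholds are at least $\lambda_{k+1}$.

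We record some numerical inequalities. Let $1\le j\le k$. Put $\kappa_j=1+1/(n-j)$ in the real case and $\kappa_j=1$ otherwise. Then
$$
\kappa_j\lambda_{j+1}>\gamma_j,\qquad h_{k+1}<d-k-1 .
$$
The second inequality is immediate. In the real case the first is equivalent to $\lambda_{j+1}-\lambda_j>j/(n-j+1)$. The left side is $n-2j-2\ge2$, except for $(n,j)=(7,2)$, where the inequality reads $3/4>1/3$. In the two other cases $\lambda_{j+1}-\gamma_j$ equals $2(j+2)(n-2j-1)$ and $4((j+2)n-j(j+3))$ respectively, and both are positive.

We may therefore fix $b>0$ so small that the numbers $s_j=h_{j+1}+b$ satisfy
\begin{equation}\label{num}
\kappa_j(s_l+b)(h-s_l-b)>\gamma_j\quad(1\le j\le l\le k),\qquad s_k+b<d-k-1 .
\end{equation}

\subsection{} Constants never depend on $M$. They may depend on $X$, $r_0$ and the parameters indicated.

Choose a triangulation of $M$ whose simplices have diameter at most $1$ and are uniformly bi-Lipschitz to the standard simplex \cite{BDG}. (For covers of a fixed manifold, lift a fixed triangulation.) Its closed $d$-simplices are the \emph{cells}. A \emph{cellular set} is a set of cells, which we identify with their union; Boolean operations on cellular sets are performed on sets of cells. We write $|S|$ for the volume of $S$, $\|\cdot\|_S$ for the norm of $L^2(S)$, and $N_\rho(S)$ for the set of cells at distance at most $\rho$ from $S$.

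Let $I_r$ and $K$ be the operators on $L^2(M)$ induced by the kernels $1_{\dist(x,y)\le r}$ and $e^{-(h+1)\dist(x,y)}$ on $X$. For $g\ge0$ we have the Harnack inequality
\begin{equation}\label{harnack}
Kg(x)\le e^{(h+1)\dist(x,y)}Kg(y).
\end{equation}
For cellular $S$, bounded geometry gives
\begin{equation}\label{nbhd}
K1_{N_\rho(S)}\le C_\rho K1_S,\qquad I_r1_{N_\rho(S)}\le C_\rho I_{r+\rho+2}1_S .
\end{equation}

For $0\le i\le k$ let $P_i$ be the spectral projection of the Laplacian for the interval $[0,\lambda_i]$, and let $P_{-1}=0$. Put
$$m_i(S)=\|P_i1_S\|^2 .$$
Thus $m_0(S)=|S|^2/\vol(M)$.

For $i\le k+1$ the spherical function of $X$ with eigenvalue $\lambda_i$ is positive and is $O(e^{(h_i-h)r})$ at distance $r$. It dominates in absolute value the spherical functions with larger eigenvalue. So Theorem~\ref{spec}(i) gives
\begin{equation}\label{ball}
\langle I_r1_S,1_S\rangle\le Ce^{h_{i+1}r}|S|+C_r\,m_i(S)\qquad(0\le i\le k).
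\end{equation}
It also gives constants $\mu_0>\dots>\mu_{k+1}>0$ such that, for $i\le k$, $K$ acts by $\mu_i$ on the $\lambda_i$-eigenspace and has norm at most $\mu_{i+1}$ on $\ker P_i$. Set
$$
\omega(x)=\max_{0\le i\le k}\ \inf_{t=1,2,\dots}\left((\mu_0/\mu_i)^t\sqrt x+(\mu_{i+1}/\mu_i)^t\right).
$$
This function is non-decreasing and tends to $0$ with $x$.

\begin{lem}\label{dom}
If $G$ takes values in a Euclidean space and $|KG|\le K1_S$ pointwise, then $\|P_iG\|\le\omega(m_i(S)/|S|)\,|S|^{1/2}$.
\end{lem}
\begin{proof}
Since the kernel of $K$ is positive, for all $t\ge1$ we have
$$\mu_i^t\|P_iG\|\le\|K^tG\|\le\|K^t1_S\|\le\mu_0^t\,m_i(S)^{1/2}+\mu_{i+1}^t|S|^{1/2}.\qedhere$$
\end{proof}

\subsection{} Fix $0\le i\le k$ and consider a sequence of pairs $(M,S)$, where $S\subset M$ has positive measure and $m_{i-1}(S)=o(|S|)$. We omit the index of the sequence, and divide the volume measure by $|S|$ so that $|S|=1$. The operators are unchanged.

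A sequence of sets $D\subset M$ is \emph{dominated} if $K1_D\le\Lambda K1_S$ for a constant $\Lambda\ge1$; then $|D|\le\Lambda$. A sequence of functions $\varphi>0$ is \emph{non-degenerate on $D$} if
$$\lim_{\delta\to0}\ \limsup|D\cap\{\varphi\le\delta\}|=0 .$$
The following proposition is a weighted variant of Kun's decomposition into expanders \cite{Kun}.

\begin{prop}\label{part}
There are functions $\varphi>0$ satisfying the Harnack inequality \eqref{harnack}, with $\|\varphi\|\le1+o(1)$, and partitions of $M$ into cellular sets $M_a$, with the following properties. Here $\nu$ is the measure with density $\varphi^2$, and $D$ is any dominated sequence.
\begin{itemize}
\item[(i)] $\int_D\varphi\le\omega(|D|)|D|^{1/2}+o(1)$. If $D\subset S$, then $m_i(D)\le\int_D\varphi+o(1)$.
\item[(ii)] If $\varphi$ is non-degenerate on $D$, then $\sum_{a\ne a'}\langle K1_{D\cap M_a},1_{D\cap M_{a'}}\rangle=o(1)$.
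\item[(iii)] If $\int_{D\cap M_a}\varphi\le\theta\,\nu(M_a)$ for all $a$, where $\theta=O(1)$, then
$$\sum_a m_i(D\cap M_a)\le\theta\int_D\varphi+o(1).$$
\end{itemize}
\end{prop}
\begin{proof}
Let $T=K/\mu_i$. Suppose $G=(1_{D_a})_a$, where the $D_a$ partition a set dominated with constant $\Lambda$. Lemma~\ref{dom} gives $\|P_{i-1}G\|\le\Lambda\,\omega(m_{i-1}(S))$. So if $t\to\infty$ slowly enough, there is a positive sequence $\varepsilon\to0$ such that
\begin{equation}\label{approx}
\|T^{t'}G-P_iG\|\le\Lambda\varepsilon\qquad(t\le t'\le2t)
\end{equation}
for all such $G$. Put $\varphi=T^t1_S$.

For $t_0\le t$ the function $T^{t_0}1_S$ is bounded by $(\mu_0/\mu_i)^{t_0}$. Its distance to $\varphi$ in $L^2$ is at most $(\mu_{i+1}/\mu_i)^{t_0}+o(1)$, uniformly in $t_0$. Hence $\|\varphi\|_D\le\omega(|D|)+o(1)$, which gives the first part of (i). The second part follows from $m_i(D)=\langle T^t1_D,1_D\rangle+o(1)$.

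Let $\pi$ be the symmetric measure on $M\times M$ given by $\pi(U\times U')=\langle T(\varphi1_U),\varphi1_{U'}\rangle$. Its total mass is $O(1)$. We choose the $M_a$ successively. If $M^a=M\setminus(M_1\cup\dots\cup M_{a-1})$ is not empty, let $M_a$ have least $\nu$-measure among the non-empty cellular $U\subset M^a$ such that
$$\pi(U\times(M^a\setminus U))\le\varepsilon^{1/4}\nu(U).$$
The set $U=M^a$ qualifies. We get $\sum_{a\ne a'}\pi(M_a\times M_{a'})=o(1)$. The sum in (ii) is therefore at most $C|D\cap\{\varphi\le\delta\}|+\delta^{-2}o(1)$ for every $\delta>0$, which proves (ii).

For (iii), put $D_a=D\cap M_a$, $G=(1_{D_a})_a$ and $u=(u_a)_a=T^tG/\varphi$. Then $|u|\le\Lambda$, and by \eqref{approx}
$$
\tfrac12\int|u(x)-u(y)|^2\,d\pi=\int|u|^2\varphi\,(T\varphi-\varphi)+\langle T^tG-T^{t+1}G,T^tG\rangle=O(\varepsilon).
$$
Let $\bar u$ be obtained by taking the $\nu$-average of $u$ on each cell. By the Harnack inequality, the densities of $\pi$ and of $\nu\otimes\nu$ vary by a bounded factor on each product of two cells. Moreover $\nu(U)\le C\pi(U\times U)$ when $U$ is a cell. Jensen's inequality therefore gives
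$$
\int|\bar u(x)-\bar u(y)|^2\,d\pi=O(\varepsilon),\qquad\int|u-\bar u|^2\,d\nu=O(\varepsilon).
$$

Let $c_a=\nu(M_a)^{-1}\int u_a\,d\nu$ and $v_a=(\bar u_a-c_a)_+$. By Markov's inequality $\nu\{v_a>0\}<\nu(M_a)$. The minimality of $M_a$ then shows that every set $U=M^a\cap\{v_a^2>y\}$, $y>0$, satisfies $\varepsilon^{1/4}\nu(U)\le\pi(U\times(M^a\setminus U))$. Integrate in $y$, sum over $a$ and apply the Cauchy--Schwarz inequality:
$$
\varepsilon^{1/4}\sum_a\int_{M^a}v_a^2\,d\nu\le\sum_a\int2\bar u_a(x)\,|\bar u_a(x)-\bar u_a(y)|\,d\pi=O(\varepsilon^{1/2}).
$$
Since $u_a\le c_a+v_a+|u_a-\bar u_a|$ and $|D|=O(1)$, it follows that
$$
\sum_am_i(D_a)=\sum_a\int_{D_a}u_a\varphi+o(1)\le\sum_ac_a\int_{D_a}\varphi+o(1)\le\theta\sum_a\int u_a\,d\nu+o(1).
$$
Finally $\sum_a\int u_a\,d\nu=\int_DT^{2t}1_S=\int_D\varphi+o(1)$.
\end{proof}

\subsection{} Let $R_0$ be a large integer, to be fixed in \S~\ref{S2}, and let $R\ge R_0$ be an integer. A cellular set $A$ is \emph{$R$-closed} if
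$$
I_r1_A(x)\le e^{s_kr}\qquad(r=R_0,\dots,R)
$$
for every $x$ in a cell that does not belong to $A$. An intersection of $R$-closed sets is $R$-closed. So every cellular $S$ lies in a smallest $R$-closed set $\cl_R(S)$. It is obtained by bootstrap percolation, that is, by adding offending cells one at a time.

From now on \emph{closed} means $R_0$-closed, and $\cl=\cl_{R_0}$. Every $R$-closed set is closed.

\begin{prop}\label{closure}
If $R_0$ is large enough, then $|\cl_R(S)|\le C_R|S|$ for all cellular $S$.
\end{prop}
\begin{proof}
Put $J=\sum_{r=R_0}^Re^{-s_kr}I_{r+1}$. Since $s_k>h_{k+1}$, for large $R_0$ inequality \eqref{ball} gives
\begin{equation}\label{J}
\langle J1_S,1_S\rangle\le\tfrac12|S|+C_R\,m_k(S).
\end{equation}
Given a measurable function $\tau:M\to\RR$ whose level sets are null, define the defect of a measurable set $S$ by
$$
\df(S)=\int_S\left(1-J1_{S\cap\{\tau<\tau(x)\}}(x)\right)_+dx .
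$$

Suppose that $|\cl_R(S_0)|/|S_0|\to\infty$ along a sequence. Take $S=\cl_R(S_0)$, and choose $\tau$ compatible with the order in which the cells are added. The integrand vanishes outside $S_0$, so $\df(S)=o(|S|)$.

We prove by induction on $i=-1,0,\dots,k$ that there is a sequence of sets $S$ of positive measure with
$$\df(S)+m_i(S)=o(|S|).$$
The case $i=-1$ has just been done. The case $i=k$ contradicts \eqref{J}, because $\langle J1_S,1_S\rangle\ge|S|-\df(S)$. Given a sequence for $i-1$, normalize $|S|=1$ and apply Proposition~\ref{part}. After passing to a subsequence, the distribution of $\varphi$ on $S$ converges to a probability measure on $[0,\infty]$.

\medskip\noindent\emph{Case A. The limit has an atom at $0$.} Let $S'=S\cap\{\varphi\le\delta\}$, where $\delta\to0$ so slowly that $|S'|$ tends to the mass of the atom. By the Harnack inequality, $\varphi\le C_R\delta$ within distance $R+1$ of $S'$. The part of $S\setminus S'$ in this region therefore has measure $o(1)$, so $\df(S')=o(1)$. By Proposition~\ref{part}(i), $m_i(S')=o(1)$. Thus $S'$ is the required sequence.

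\medskip\noindent\emph{Case B. There is no atom at $0$.} Then $\varphi$ is non-degenerate on $S$, and $\int_S\min(\varphi,\varphi^2)\ge c>0$. Fix $\theta\in(0,1)$. Choose initial segments $D_a=S\cap M_a\cap\{\tau<\tau_a\}$ with
$$\int_{D_a}\varphi=\min\Big(\theta\nu(M_a),\int_{S\cap M_a}\varphi\Big),$$
and let $D$ be their union. Then $c\theta\le\int_D\varphi\le\theta+o(1)$, so $|D|$ is bounded below. Since the kernel of $J$ is at most a constant times that of $K$, Proposition~\ref{part}(ii) gives $\sum_a\df(D_a)=o(1)$. Parts (iii) and (i) give
\begin{align*}
\sum_am_i(D_a)&\le\min\left(\theta^2,\ c^{-1}\omega(|D|)^2|D|\right)+o(1)\\
&\le\max\left(\theta,\ c^{-1}\omega(\theta)^2\right)|D|+o(1).
\end{align*}
Now let $\theta\to0$ slowly. Then $\sum_a(\df(D_a)+m_i(D_a))=o(\sum_a|D_a|)$, and one of the $D_a$ gives the required sequence.
\end{proof}

The closure is local in the following sense. If $A=\cl_R(S)$ and $U\supset S$ is cellular, then
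\begin{equation}\label{local}
A\setminus U\subset\cl_R\big(A\cap U\cap N_R(A\setminus U)\big).
\end{equation}
This follows by induction on the order of addition, since a cell is added only because of cells within distance $R$ of it.

Take $U=N_{\rho'}(S)$. The set in parentheses then lies in a shell of width $R+1$ around $S$. Choosing $\rho'\le\rho$ by the pigeonhole principle and using Proposition~\ref{closure} twice, we obtain
\begin{equation}\label{tail}
|\cl_R(S)\setminus N_\rho(S)|\le C_R|S|/\rho .
\end{equation}

\section{Spectral results: differential forms}\label{S2}

The constants $C$ of this section do not depend on $R_0$. We write $\cD=\mathrm d+\mathrm d^*$.

\subsection{} We begin with a Bochner inequality. It combines the Hessian estimate for Poincar\'e series, familiar from \cite{BCG,CMW}, with the refined Kato inequality, used for Kleinian groups in \cite{CP}.

Fix a smooth $\psi:\RR\to[0,1]$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Let $Z$ be a cellular set, $\tilde Z$ its preimage in $X$, $r\ge4$, and $s=s_l+b$ with $1\le l\le k$. Define a smooth function on $M$ by
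$$
u_{Z,r}(x)=\int_{\tilde Z}(\cosh\dist(x,y))^{-s}\,\psi(\dist(x,y)-r)\,dy .
$$
Call $x$ \emph{good} if $u_{Z,r}(x)>0$ and $e^{-sr}I_r1_Z(x)\le\varepsilon_1u_{Z,r}(x)$. Here $\varepsilon_1>0$ is a sufficiently small constant depending only on $X$.

\begin{lem}\label{bochner}
Let $1\le j\le l$, and let $\alpha$ be a $j$-form of Sobolev class $H^1$ whose support consists of good points. Then $\|\alpha\|\le C\|\cD\alpha\|$ in each of the following cases:
\begin{itemize}
\item[(i)] $\alpha$ is a form on $M$;
\item[(ii)] $l=k$, and $\alpha$ is a form on a regular superlevel set $\Omega=\{u_{Z,r}\ge c\}$ whose pull-back to $\partial\Omega$ vanishes.
\end{itemize}
\end{lem}
\begin{proof}
Let $g$ be the metric and $z=\nabla\log\cosh\dist(\cdot,y)$, so that $|z|\le1$. We have
$$\Hess\log\cosh\dist(\cdot,y)=g-z\otimes z+\textstyle\sum_aJ_az\otimes J_az,$$
where the $J_a$ are the $h-d+1\in\{0,1,3\}$ local complex structures of $X$. Write $u=u_{Z,r}$. Let $\bar z$, $Q$, $Q'$ be the averages of $z$, $z\otimes z$, $\sum J_az\otimes J_az$ with respect to the integrand defining $u$. At a good point,
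$$
p:=\frac{\nabla u}u=-s\bar z+O(\varepsilon_1),\qquad-\frac{\Hess u}u=s(g+Q')-s(s+1)Q+O(\varepsilon_1).
$$
Here $Q\ge\bar z\otimes\bar z$, $\tr Q\le1$, $Q'\ge0$ and $\tr Q'=(h-d+1)\tr Q$. Taking traces and using $s\ge h-d$, we get $\Delta u/u\ge s(h-s)-O(\varepsilon_1)$ for the positive Laplacian $\Delta$.

In case (ii) the outer normal of $\Omega$ is $\mathbf n=-p/|p|$, and $Q(\mathbf n,\mathbf n)\ge|p|^2/s^2-O(\varepsilon_1)$. Put $q=d-j$; then $q-1>s$ by \eqref{num}. The trace of the second fundamental form $-\Hess u/|\nabla u|$ on any $q$-plane tangent to $\partial\Omega$ is at least
$$
\frac{s(q-1-s)+(1+1/s)|p|^2-O(\varepsilon_1)}{|p|}\ \ge\ \kappa_j|p| .
$$

The Weitzenb\"ock curvature term on $j$-forms is at least $-\gamma_j$.\footnote{It is minus the Casimir operator of the isotropy group. The eigenvalue of this operator is $j(n-j)$ in the real case. In the complex case the eigenvalues are $2(n+1)(a+a')-4aa'$ with $a+a'\le j$. In the quaternionic case they are bounded by the numbers $4(n+2)a+4(n+1)a'-4aa'$ with $a+a'=j$ and $a\ge a'\ge0$.} Reilly's formula \cite[Theorem 3]{RS} therefore gives
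$$
\|\cD\alpha\|^2\ge\int\left(|\nabla\alpha|^2-\gamma_j|\alpha|^2\right)+\kappa_j\int_{\partial\Omega}|p|\,|\alpha|^2 .
$$
In case (i) there are no boundary terms, here or below. Kato's inequality gives
$$\kappa\big|\nabla|\alpha|\big|^2\le|\nabla\alpha|^2+C_\kappa|\cD\alpha|^2$$
for $\kappa=1$. In the real case its refinement \cite[Theorem 6.3]{CGH} gives this for every $\kappa<\kappa_j$: one applies the underlying algebraic inequality to the component of $\nabla\alpha$ killed by the symbols of $\mathrm d$ and $\mathrm d^*$. Finally, expanding $\big|\nabla|\alpha|-|\alpha|p\big|^2\ge0$ and integrating by parts gives
$$
\int\big|\nabla|\alpha|\big|^2\ge\int\frac{\Delta u}u|\alpha|^2-\int_{\partial\Omega}|p|\,|\alpha|^2 .
$$
Together these yield $C\|\cD\alpha\|^2\ge(\kappa s(h-s)-\gamma_j-O(\varepsilon_1))\|\alpha\|^2$. We conclude by \eqref{num}.
\end{proof}

\begin{lem}\label{thin}
For every $\varepsilon>0$ there is $r(\varepsilon)$ with the following property. Let $1\le j\le k$, and let $Z$ be a cellular set on which $I_r1_Z\le e^{s_jr}$ for some $r\ge r(\varepsilon)$. Then $\|\alpha\|_Z\le\varepsilon\|\alpha\|$ for every harmonic $j$-form $\alpha$ on $M$.
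\end{lem}
\begin{proof}
Fix $L$ and use $u_{Z,r-L}$ with $l=j$. Within distance $L$ of $Z$ it is bounded below in terms of $L$, while $e^{-s(r-L)}I_{r-L}1_Z\le C_Le^{-br}$. So these points are good when $r$ is large. Lemma~\ref{bochner}, applied to $(1-\dist(\cdot,Z)/L)_+\,\alpha$, gives $\|\alpha\|_Z\le C\|\alpha\|/L$.
\end{proof}

Put $\varepsilon_0=4^{-k-4}$. We call $Z$ \emph{$j$-thin} if it satisfies the hypothesis of the lemma with $\varepsilon=\varepsilon_0$.

\subsection{} Let $L$ be large and let $R_0$ be large in terms of $L$. For $A$ closed, consider $u_{A,R_0-L}$ with $l=k$. Within distance $1$ of $A$ it is at least $3c_0$, for a constant $c_0>0$ independent of $L$ and $R_0$. Choose $c\in[c_0,2c_0]$ that is a regular value of these finitely many functions on $M$, and put
$$\Omega(A)=\{u_{A,R_0-L}\ge c\}.$$
This domain increases with $A$. It contains the $1$-neighbourhood of $A$ in its interior and lies in $N_{R_0}(A)$.

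Homology will have real coefficients. Let $V_j(A)$ be the image of $H_{d-j}(\Omega(A))$ in $H_{d-j}(M)$. By Poincar\'e duality we regard it as a space of harmonic $j$-forms. The first part of the next proposition is an analogue, for closed sets, of the automorphic Lefschetz property of \cite{BC1}, which also comes from the gap on forms.

\begin{prop}\label{hodge}
One can fix $L$ and $R_0$ so that, for every closed $A$:
\begin{itemize}
\item[(i)] for $1\le j\le k$, the map $H_{d-j}(\Omega(A))\to H_{d-j}(M)$ is injective;
\item[(ii)] for $1\le j<k$ and every harmonic $j$-form $v$ on $M$,
$$\|v\|_{M\setminus A}\le\varepsilon_0\|v\|\ \text{ if }v\in V_j(A),\qquad\|v\|_A\le\varepsilon_0\|v\|\ \text{ if }v\perp V_j(A).$$
\end{itemize}
\end{prop}
\begin{proof}
Write $\Omega=\Omega(A)$. Within distance $L$ of $M\setminus A$ we have $I_{R_0-L}1_A\le e^{s_kR_0}$. So the points of $\Omega$ in this region are good once $R_0$ is large.

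Let $\alpha$ be a form on $\Omega$, of degree between $1$ and $k$, with zero pull-back to $\partial\Omega$. We extend it by zero to $M$. Lemma~\ref{bochner}(ii), applied to $(1-\dist(\cdot,M\setminus A)/L)_+\,\alpha$, gives
\begin{equation}\label{H1}
\|\alpha\|_{M\setminus A}\le C\|\cD\alpha\|_\Omega+C\|\alpha\|/L .
\end{equation}
Let $\chi=(1-\dist(\cdot,A))_+$, and let $\Pi$ be the harmonic projection on $M$. Theorem~\ref{spec}(ii) gives $\|\chi\alpha-\Pi(\chi\alpha)\|\le C\|\cD(\chi\alpha)\|$. With \eqref{H1} this yields
\begin{equation}\label{H2}
\|\alpha-\Pi\alpha\|\le C\|\cD\alpha\|_\Omega+C\|\alpha\|/L .
\end{equation}

We now use Hodge theory on $\Omega$ with relative boundary conditions. The harmonic fields represent $H^j(\Omega,\partial\Omega)=H_{d-j}(\Omega)$. Extension by zero commutes with $\mathrm d$, so the map in (i) is $\alpha\mapsto\Pi\alpha$. By \eqref{H2} it is injective for large $L$. Inequalities \eqref{H1} and \eqref{H2} also give the first half of (ii).

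If $\alpha$ is an exact eigenform of the relative Laplacian, then $\Pi\alpha=0$, and \eqref{H2} bounds its eigenvalue below. A coexact eigenform $\beta$ has the same eigenvalue as $\mathrm d\beta$. So the relative Laplacian has a uniform spectral gap in degrees $1\le j<k$.

Let $v$ be a harmonic form on $M$ of such a degree, and let $Z=N_1(A)\setminus A$. By \eqref{nbhd} we have $I_{R_0-3}1_Z\le Ce^{s_kR_0}$ on $Z$. Since $s_k<s_j$, Lemma~\ref{thin} gives $\|\cD(\chi v)\|\le\|v\|_Z\le\|v\|/L$ for large $R_0$. By the relative gap, $\chi v$ is within $C\|v\|/L$ of a harmonic field on $\Omega$. By \eqref{H2} it is then within $C\|v\|/L$ of $V_j(A)$. If $v\perp V_j(A)$, we get $\|v\|_A^2\le\langle\chi v,v\rangle\le C\|v\|^2/L$.
\end{proof}

The integer $R_0$ is now fixed. Until the end of \S~\ref{S3} we also fix $j$ with $1\le j<k$, and write $V=V_j$.

\begin{lem}\label{lattice}
Let $A,B_1,\dots,B_N$ be closed, with $N\le k+2$.
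\begin{itemize}
\item[(i)] $V(A)\cap\sum_aV(B_a)=\sum_aV(A\cap B_a)$.
\item[(ii)] If $A\subset B_1\cup B_2\cup Z$ with $Z$ $j$-thin, then $V(A)=V(A\cap B_1)+V(A\cap B_2)$.
\end{itemize}
\end{lem}
\begin{proof}
Put $B=\bigcup B_a$ and $W=\sum V(B_a)$. We prove (i) by induction on $N$, together with the estimate
$$\|v'\|_{M\setminus B}\le4^N\varepsilon_0\|v'\|\qquad(v'\in W).$$
For $N=1$ the estimate is in Proposition~\ref{hodge}. Assume it for $N$, and let $v\in V(A)$ be orthogonal to every $V(A\cap B_a)$. Proposition~\ref{hodge} gives $\|v\|_B\le(N+1)\varepsilon_0\|v\|$. Hence $|\langle v,v'\rangle|\le\frac12\|v\|\|v'\|$ for all $v'\in W$.

In particular $v=0$ if $v\in W$, which proves (i). We also get $\|v\|,\|v'\|\le2\|v+v'\|$. Every element of $V(A)+W$ has the form $v+v'$, so the estimate follows for $N+1$ sets.

For (ii), let $v\in V(A)$ be orthogonal to $V(A\cap B_1)$ and $V(A\cap B_2)$. Its norm on each of $M\setminus A$, $A\cap B_1$, $A\cap B_2$ and $Z$ is at most $\varepsilon_0\|v\|$. So $v=0$.
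\end{proof}

\section{Relations among small homology classes}\label{S3}

\subsection{} A closed set $S$ is \emph{irreducible} if $V(S)\ne0$ and $V(S)\ne V(U)+V(U')$ for all closed proper subsets $U,U'$ of $S$. For every closed $A$, the space $V(A)$ is the sum of the $V(S)$ with $S\subset A$ irreducible. The reader may think of an irreducible set as a thickened totally geodesic submanifold, although we do not prove or use such a description.

By Lemma~\ref{lattice}(ii), if $S$ is irreducible then
\begin{equation}\label{prime}
S=U\cup U'\cup Z,\ \ Z\ j\text{-thin}\quad\Longrightarrow\quad S=\cl(U)\ \text{ or }\ S=\cl(U').
\end{equation}
Here $U$ and $U'$ are any cellular sets, possibly empty.

\begin{lem}\label{irr}
There are $C,\eta_*>0$ such that every irreducible $S$ has the following properties.
\begin{itemize}
\item[(i)] If $S=U\sqcup U'$ is a cellular partition, then
$$\min(|U|,|U'|)\le C\,|S\cap N_{R_0}(U)\cap N_{R_0}(U')| .$$
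\item[(ii)] For cellular $U\subset S$ and $\rho\ge1$, we have $\min(|U|,|S\setminus N_\rho(U)|)\le C|S|/\rho$.
\item[(iii)] $m_j(S)>\eta_*|S|$.
\end{itemize}
\end{lem}
\begin{proof}
Part (i) follows from \eqref{prime}, \eqref{local} and Proposition~\ref{closure}. For (ii), apply (i) to $S\cap N_{\rho'}(U)$ and its complement, with $\rho'\le\rho$ chosen by the pigeonhole principle.

For (iii), let $r\ge r(\varepsilon_0)$, and let $U$ consist of the cells of $S$ containing a point where $I_r1_S>e^{s_jr}$. Then $S\setminus U$ is $j$-thin. So $S=\cl(U)$, and $|U|\ge|S|/C$ with $C$ independent of $r$. Hence $\langle I_{r+1}1_S,1_S\rangle\ge e^{s_jr}|S|/C$. Since $s_j>h_{j+1}$, the claim follows from \eqref{ball} for a large fixed $r$.
\end{proof}

\begin{lem}\label{dich}
For every $\delta>0$ there is $R=R(\delta)$ such that, if $A$ is $R$-closed and $S$ is irreducible, then $S\subset A$ or $|S\cap A|\le\delta|S|$.
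\end{lem}
\begin{proof}
Suppose that neither holds. By \eqref{prime} we have $S=\cl(S\setminus A)$, so $|S\setminus A|\ge|S|/C$. Put
$$Z=S\cap N_\rho(S\cap A)\cap N_\rho(S\setminus A).$$
By Lemma~\ref{irr}(ii) and Proposition~\ref{closure}, we can choose $\rho=\rho(\delta)$ so that $|\cl(S\setminus Z)|<|S|$.

Every $x\in Z$ is within distance $\rho+1$ of a point $y$ in a cell outside $A$. With $r=R-2\rho-3$, inequality \eqref{nbhd} gives
$$I_r1_Z(x)\le C_\rho I_R1_A(y)\le C_\rho e^{s_kR}.$$
Since $s_k<s_j$, the set $Z$ is $j$-thin for large $R$. This contradicts \eqref{prime}.
\end{proof}

The next lemma is what allows us to pass from one eigenvalue to the next.

\begin{lem}\label{drop}
Let $1\le l\le j$ and $\eta>0$. There is $\delta\in(0,1)$ such that, for every $R$, there is $\eta'>0$ with the following property. Suppose that $S$ is irreducible and
$$m_{l-1}(S)\le\eta'|S|,\qquad m_l(S)>\eta|S| .$$
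Then some closed set $E$ with $|E|<|S|$ contains every irreducible $S'\subset\cl_R(S)$ such that $|S'|\le\delta|S|$ and $m_l(S')>\eta|S'|$.
\end{lem}
\begin{proof}
Let $R'=R(\eta/4)$. Choose $\eta''>0$ with $\omega(\eta'')^2<\eta/4$. Then choose $\delta$ so that
$$C_{R'}\delta<1,\qquad\eta^{-2}\omega(2\delta)^2<\eta''/4,$$
where $C_{R'}$ is the constant of Proposition~\ref{closure}.

Select successively sets $S'_1,S'_2,\dots$ as in the statement, each meeting the union of its predecessors in at most a fraction $\eta/4$ of its own volume. Stop when their union $U$ has volume at least $\delta|S|$, or when no further choice is possible. If $|U|<\delta|S|$ at the end, then $E=\cl_{R'}(U)$ has the required properties, by Lemma~\ref{dich}.

Otherwise $\delta|S|\le|U|\le2\delta|S|$. The disjoint sets $U_a=S'_a\setminus\bigcup_{a'<a}S'_{a'}$ satisfy $m_l(U_a)\ge\eta|U_a|/4$, by the triangle inequality. Lemma~\ref{dom}, applied to $G=(1_{U_a})_a$, then gives
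\begin{equation}\label{heavy}
m_l(U)\ge\eta''|U| .
\end{equation}
Suppose this happens along a sequence with $R$ fixed and $\eta'\to0$. Normalize $|S|=1$ and apply Proposition~\ref{part} with $i=l$. By \eqref{tail} we can fix $\rho$ with $|U\setminus N_\rho(S)|\le\eta''\delta/8$. The set $N_\rho(S)$ is dominated, by \eqref{nbhd}.

We have $\int_S\varphi\ge\eta-o(1)$ and $\|\varphi\|\le1+o(1)$. So $\varphi\ge\eta/2$ on a part of $S$ of measure at least $\eta^2/4-o(1)$. Lemma~\ref{irr}(ii) and the Harnack inequality show that $\varphi$ is non-degenerate on $S$, and then on $N_\rho(S)$.

By Proposition~\ref{part}(ii) and Lemma~\ref{irr}(i), every union of parts $M_a$ meets $S$ in measure $o(1)$ or $1-o(1)$. Hence a single part $M_*$ contains all but $o(1)$ of $S$. By Proposition~\ref{part}(ii) again, it contains all but $o(1)$ of $N_\rho(S)$. Moreover $\nu(M_*)\ge(\int_{S\cap M_*}\varphi)^2\ge\eta^2-o(1)$.

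Let $D=U\cap N_\rho(S)\cap M_*$. Eventually $|U\setminus D|\le\eta''|U|/4$, so \eqref{heavy} gives $m_l(D)\ge\eta''|U|/4$. On the other hand, parts (iii) and (i) of Proposition~\ref{part} give
$$
m_l(D)\le\frac{(\int_D\varphi)^2}{\nu(M_*)}+o(1)\le\eta^{-2}\omega(2\delta)^2|U|+o(1).
$$
This contradicts the choice of $\delta$.
\end{proof}

\subsection{} Let $W$ be a sum of at most $k$ spaces $V(E)$, with $E$ closed, and put $F(A)=(V(A)+W)/W$. Lemma~\ref{lattice}(i) gives
\begin{equation}\label{F}
\begin{split}
F(A)\cap F(B)&=F(A\cap B),\\
F(A)\cap(F(B)+F(B'))&=F(A\cap B)+F(A\cap B').
\end{split}
\end{equation}
For a finite indexed family $\cA=(A_a)$ of closed sets, let $H_p(\cA;F)$ be the homology of the alternating \v Cech complex
$$C_p(\cA;F)=\bigoplus_{a_0<\dots<a_p}F(A_{a_0}\cap\dots\cap A_{a_p}).$$
We omit $F$ when it is understood.

If every member of $\cA$ lies in a member of $\cB$, we have the usual refinement map $H_p(\cA)\to H_p(\cB)$. It is independent of choices and compatible with composition. Write $\cA|A$ for the family $(A_a\cap A)$. We need three formal facts.

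\medskip
(a) There is a long exact sequence, natural for inclusions of families,
$$
H_p(\cA)\oplus H_p(\{A\})\to H_p(\cA\cup\{A\})\xrightarrow{\ \partial\ }H_{p-1}(\cA|A)\to H_{p-1}(\cA)\oplus H_{p-1}(\{A\}).
$$
Indeed, the quotient of $C_*(\cA\cup\{A\})$ by $C_*(\cA)\oplus C_*(\{A\})$ is $C_{*-1}(\cA|A)$. Note that $H_0(\{A\})=F(A)$ and $H_p(\{A\})=0$ for $p>0$.

\medskip
(b) If $U,U'\subset S$ are closed and $F(S)=F(U)+F(U')$, then the refinement map $H_*(\cA\cup\{U,U'\})\to H_*(\cA\cup\{S\})$ is an isomorphism. To see this, filter both complexes by the number of indices from $\cA$. On the graded pieces, the claim is the exactness of
$$0\to F(B\cap U\cap U')\to F(B\cap U)\oplus F(B\cap U')\to F(B\cap S)\to0$$
for closed $B$, which follows from \eqref{F}. Members with $F=0$ contribute nothing. So, without changing the homology, we may replace each member of a family by irreducible subsets on which $F\ne0$.

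\medskip
(c) Let $E$ be closed, and let $F'$ be defined with $W+V(E)$ in place of $W$. If a class in $H_p(\cB;F)$ vanishes in $H_p(\cB;F')$, then its image in $H_p(\cB\cup\{E\};F)$ comes from $H_p(\{E\};F)$. Indeed, by \eqref{F} the kernel of the surjection $C_*(\cB;F)\to C_*(\cB;F')$ is $C_*(\cB|E;F)$, and $\cB|E$ refines $\{E\}$.

\subsection{} Let $\cF(A,w)$ be the family of all closed subsets of $A$ of volume at most $w$.

\begin{thm}\label{vanish}
There are $c,C>0$ such that, for $w\le c\vol(M)$ and $p\ge j$, the map
$$H_p(\cF(M,w);V_j)\to H_p(\cF(M,Cw);V_j)$$
is zero.
\end{thm}
\begin{proof}
We choose constants by descending induction. Put $\eta_{j+1}=\eta_*$ and $L_{j+1}=1$. For $l=j,\dots,1$, proceed as follows.
\begin{itemize}
\item Let $\delta$ be given by Lemma~\ref{drop} for $\eta=\eta_{l+1}$, and put $\delta_l=\min(\delta,1/(2L_{l+1}))$.
\item Let $R_l=R(\delta_l)$ be given by Lemma~\ref{dich}.
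\item Let $\eta_l$ be the number $\eta'$ of Lemma~\ref{drop} for $R=R_l$.
\item Put $L_l=\max(L_{l+1},C_{R_l})$, with $C_{R_l}$ as in Proposition~\ref{closure}.
\end{itemize}
We prove the following for $i=j+1,\dots,1$.
\begin{quote}
$(*_i)$ Let $A_0$ be closed, let $w>0$, and let $W$ be a sum of at most $i-1$ spaces $V(E)$. Suppose that $m_{i-1}(S)\le\eta_i|S|$ for every irreducible $S\in\cF(A_0,w)$ with $F(S)\ne0$. Then
$$H_p(\cF(A_0,w);F)\to H_p(\cF(A_0,L_iw);F)$$
is zero for $p\ge j+1-i$.
\end{quote}
Since $m_0(S)=|S|^2/\vol(M)$, the theorem is $(*_1)$ with $A_0=M$.

For $i=j+1$, Lemma~\ref{irr}(iii) shows that $F$ vanishes on the irreducible members of $\cF(A_0,w)$, hence on all its members.

Now let $i\le j$, so that $p\ge1$. By (b), it is enough to consider a class $\xi\in H_p(\cA)$, where $\cA$ consists of irreducible members of $\cF(A_0,w)$ with $F\ne0$. Let $S$ be a member of $\cA$ of greatest volume. We shall remove $S$ and add only sets of smaller volume, without changing the image of $\xi$ in $H_p(\cF(A_0,L_iw))$. Volumes of cellular sets take finitely many values, so repeating this step ends with the empty family. That will prove $(*_i)$.

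Let $l$ be the least integer in $[i,j]$ with $m_l(S)>\eta_{l+1}|S|$. It exists by Lemma~\ref{irr}(iii). We have $m_{l-1}(S)\le\eta_l|S|$, by minimality if $l>i$ and by hypothesis if $l=i$. Put
$$A=A_0\cap\cl_{R_l}(S),$$
so that $|A|\le L_iw$. Let $E$ be the set given by Lemma~\ref{drop}, intersected with $A$. Let $\cA'$ consist of the members of $\cA$ not contained in $A$.

The family $\cA$ refines $\cA'\cup\{A\}$. Let $\xi'$ be the image of $\xi$, and let
$$\zeta=\partial\xi'\in H_{p-1}(\cA'|A).$$
By Lemma~\ref{dich} and the maximality of $|S|$, the members of $\cA'|A$ have volume at most $\delta_l|S|$.

By the choice of $E$, the hypothesis of $(*_{l+1})$ holds for the set $A$, the number $\delta_l|S|$ and the space $W+V(E)$. Also $p-1\ge j+1-(l+1)$. Hence $\zeta$ vanishes in $H_{p-1}(\cF(A,|S|/2);F')$. Put
$$\cB=\cF(A,|S|/2)\cup\{E\}.$$
By (c), the image of $\zeta$ in $H_{p-1}(\cB;F)$ comes from $H_{p-1}(\{E\};F)$. It is therefore zero if $p>1$. It is also zero if $p=1$, because $F(E)\to F(A)$ is injective and, by (a), $\zeta$ maps to zero in $H_0(\{A\})$.

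Since $\cB$ refines $(\cA'\cup\cB)|A$, the image of $\xi'$ in $H_p(\cA'\cup\cB\cup\{A\})$ is killed by $\partial$. By (a) it comes from $H_p(\cA'\cup\cB)$. All members of $\cB$ lie in $A_0$ and have volume less than $|S|$. Applying (b) to them completes the step.
\end{proof}

\section{Topological applications}\label{S4}

\subsection{} Part (1) of Theorem~\ref{T0} is the case $\Sigma=M$ of the following statement. For the target $\RR^k$, take for $Y$ a simplex containing the image.

\begin{thm}\label{general}
There is $c>0$ with the following property. Let $\Sigma$ be a compact polyhedron and $g:\Sigma\to M$ a continuous map that is non-zero on $H_d$. Let $Y$ be a finite simplicial complex of dimension at most $k$ with $H_k(Y)=0$, and let $f:\Sigma\to Y$ be continuous. Then, for some $y\in Y$, the cells meeting $g(f^{-1}(y))$ have total volume at least $c\vol(M)$.
\end{thm}
\begin{proof}
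Suppose not. For each cell $U$ the set $f(g^{-1}(U))$ is compact. So every $y\in Y$ has a neighbourhood $O$ such that $g(f^{-1}(O))$ meets the same cells as $g(f^{-1}(y))$. Subdivide $Y$ so that the open star $O_v$ of each vertex lies in such a neighbourhood.

Let $A_v$ be the closure $\cl$ of the set of cells meeting $g(f^{-1}(O_v))$. By Proposition~\ref{closure}, $|A_v|\le w:=Cc\vol(M)$. For a simplex $\sigma$ of $Y$, let $O_\sigma$ and $A_\sigma$ be the intersections of the $O_v$ and of the $A_v$ over its vertices. Then $g(f^{-1}(O_\sigma))\subset\Omega(A_\sigma)$.

The \v Cech double complex of singular chains of the open cover $(f^{-1}(O_v))$ computes $H_*(\Sigma)$. It maps to the double complex
$$\bigoplus_{\dim\sigma=p}C_q(\Omega(A_\sigma)),$$
which is augmented to $C_*(M)$. So the total homology of the latter contains a class $\xi$ of degree $d$ with non-zero image in $H_d(M)$.

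Filter by $p$. The class $\xi$ has filtration at most $k$. By Proposition~\ref{hodge}(i), the term $E^2_{k,d-k}$ embeds in the space of $k$-cycles of $Y$ with coefficients in $H_{d-k}(M)$, which is zero. Thus $\xi$ has filtration at most $k-1$.

Now map $\xi$ to the analogous double complex for the family $\cF(M,w)$. If $c$ is small, all the domains $\Omega(A)$ that occur below are proper subsets of $M$, so that $E^1_{0,d}=0$. For $1\le j<k$, Proposition~\ref{hodge}(i) gives
$$E^2_{j,d-j}=H_j(\cF(M,w);V_j).$$
By Theorem~\ref{vanish}, a class of degree $d$ and filtration at most $j$ acquires filtration at most $j-1$ when $w$ is replaced by $Cw$. After $k-1$ such steps, $\xi$ has filtration $0$ and therefore vanishes. All these maps commute with the augmentation to $C_*(M)$, so we have a contradiction.
\end{proof}

\subsection{Families of cycles}
Triangulate $\RR^k$. A \emph{sweepout} is a chain map $\Phi$ of degree $d-k$ from the simplicial chains of $\RR^k$ to the integral currents of $M$, which vanishes on all but finitely many simplices, and whose values on the oriented $k$-simplices add up to $\pm[M]$. We ignore signs that depend only on dimensions. As in \cite{Gromov2,BS}, statements about volumes of fibres reduce to the following one.

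\begin{prop}\label{sweep}
There is $c>0$ such that every sweepout sends some simplex to a current of mass at least $c\vol(M)$.
\end{prop}
\begin{proof}
Suppose that all masses are at most $N$. By induction on dimension, we construct a sweepout $\Phi'$ by integral simplicial chains of $M$ and a homotopy $\Psi$ with
$$\Phi-\Phi'=\partial\Psi+\Psi\partial,$$
all masses being at most $CN$. Indeed, $\Phi(\sigma)-\Psi(\partial\sigma)$ has the simplicial boundary $\Phi'(\partial\sigma)$. The deformation theorem \cite{FF} writes it as $\Phi'(\sigma)+\partial\Psi(\sigma)$, with a bounded loss in mass. Since the coefficients are integers, $\Phi'(\sigma)$ involves at most $CN$ simplices.

Let $\sigma^*$ be the cell dual to $\sigma$. Then $\sum_\sigma\pm\Phi'(\sigma)\times\sigma^*$ is a $d$-cycle in $M\times\RR^k$ that projects to $\pm[M]$. Let $\Sigma$ be its support. A point of $\RR^k$ lies in at most $2^{k+1}$ dual cells. So every fibre of $\Sigma\to\RR^k$ projects to a set meeting at most $CN$ cells of $M$. Theorem~\ref{general} gives $CN\ge c\vol(M)$.
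\end{proof}

\subsection{End of the proof of Theorem~\ref{T0}}
Let $f:M\to\RR^k$ be real analytic, and suppose that all its fibres have $(d-k)$-dimensional measure at most $N$, where $0<N<\infty$. The fibres then have dimension at most $d-k$. So the preimage of an affine $i$-simplex $\sigma$ has dimension at most $d-k+i$.

For $i\ge1$, the $(d-k+i)$-dimensional measure of $f^{-1}(\sigma)$ tends to zero uniformly with the diameter of $\sigma$. To see this, embed $M$ analytically in a Euclidean space and let $\sigma$ tend to a point $y$. The affine subspaces of codimension $d-k+i$ that meet $f^{-1}(y)$ form a null set, so the measure of those that meet $f^{-1}(\sigma)$ tends to zero. The number of connected components of these intersections is bounded, by uniform finiteness in subanalytic families. The claim follows from the Cauchy--Crofton formula and the compactness of $f(M)$.

Choose a fine affine triangulation of $\RR^k$. By Sard's theorem we may translate it so that it is transverse to $f$. Then $\sigma\mapsto f^{-1}(\sigma)$ is a sweepout with masses at most $N$, and Proposition~\ref{sweep} gives (2).

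For (3), let $f$ be affine on the simplices of some triangulation of $M$, and suppose that every fibre meets at most $N$ simplices of dimension $d$. Triangulate $\RR^k$ in general position, and so finely that the same bound holds for every $f^{-1}(\sigma)$. For an $i$-simplex $\sigma$, the intersection numbers $f(\tau)\cdot\sigma\in\{0,\pm1\}$ define a simplicial $(k-i)$-cochain on $M$. Order the vertices of $M$ and take the cap product of this cochain with the fundamental cycle. The result is a sum of at most $N$ simplices with signs.

This defines a chain map whose values on the $k$-simplices add up to the fundamental cycle. Compose it with geodesic straightening. In curvature at most $-1$, geodesic simplices of dimension at least $2$ have bounded volume \cite{IY}. Since $d-k\ge2$, we obtain a sweepout with masses at most $CN$. Proposition~\ref{sweep} gives (3). \qed

\begin{thebibliography}{99}

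\bibitem{Arthur} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloquium Publications 61, 2013.

\bibitem{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.

\bibitem{AD} G. Avramidi and T. Delzant, \emph{Cellular waists of hyperbolic spaces}, arXiv:2606.13585.

\bibitem{BS} U. Bader and R. Sauer, \emph{Uniform waist inequalities in codimension two for manifolds with Kazhdan fundamental group}, Geom. Funct. Anal. (2026); arXiv:2407.19783.

\bibitem{BC1} N. Bergeron and L. Clozel, \emph{Quelques cons\'equences des travaux d'Arthur pour le spectre et la topologie des vari\'et\'es hyperboliques}, Invent. Math. 192 (2013). Numbering as in arXiv:1004.1085.

\bibitem{BC2} N. Bergeron and L. Clozel, \emph{Sur le spectre et la topologie des vari\'et\'es hyperboliques de congruence : les cas complexe et quaternionien}, Math. Ann. 368 (2017). Numbering as in arXiv:1406.3765.

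\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Lemme de Schwarz r\'eel et applications g\'eom\'etriques}, Acta Math. 183 (1999).

\bibitem{BDG} J.-D. Boissonnat, R. Dyer and A. Ghosh, \emph{Delaunay triangulation of manifolds}, Found. Comput. Math. 18 (2018).

\bibitem{CGH} D. Calderbank, P. Gauduchon and M. Herzlich, \emph{Refined Kato inequalities and conformal weights in Riemannian geometry}, J. Funct. Anal. 173 (2000).

\bibitem{CP} G. Carron and E. Pedon, \emph{On the differential form spectrum of hyperbolic manifolds}, Ann. Sc. Norm. Super. Pisa (5) 3 (2004).

\bibitem{CMW} C. Connell, D. B. McReynolds and S. Wang, \emph{The natural flow and the critical exponent}, arXiv:2302.12665.

\bibitem{EK} S. Evra and T. Kaufman, \emph{Bounded degree cosystolic expanders of every dimension}, J. Amer. Math. Soc. 37 (2024).

\bibitem{FF} H. Federer and W. Fleming, \emph{Normal and integral currents}, Ann. of Math. 72 (1960).

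\bibitem{FL} M. Fr\k{a}czyk and B. Lowe, \emph{Minimal submanifolds and waists of locally symmetric spaces}, arXiv:2412.01510 and arXiv:2609.40200.

\bibitem{Gromov1} M. Gromov, \emph{Singularities, expanders and topology of maps. Part 1}, Geom. Funct. Anal. 19 (2009).

\bibitem{Gromov2} M. Gromov, \emph{Singularities, expanders and topology of maps. Part 2}, Geom. Funct. Anal. 20 (2010).

\bibitem{Guth} L. Guth, \emph{The waist inequality in Gromov's work}, in: The Abel Prize 2008--2012, Springer, 2014.

\bibitem{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem{IY} H. Inoue and K. Yano, \emph{The Gromov invariant of negatively curved manifolds}, Topology 21 (1982).

\bibitem{KKL} T. Kaufman, D. Kazhdan and A. Lubotzky, \emph{Isoperimetric inequalities for Ramanujan complexes and topological expanders}, Geom. Funct. Anal. 26 (2016).

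\bibitem{Kun} G. Kun, \emph{On sofic approximations of property (T) groups}, arXiv:1606.04471.

\bibitem{Millson} J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976).

\bibitem{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

\bibitem{RS} S. Raulot and A. Savo, \emph{A Reilly formula and eigenvalue estimates for differential forms}, J. Geom. Anal. 21 (2011); arXiv:1003.0817.

\end{thebibliography}

\end{document}
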